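\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\A}{\mathcal A}
\newcommand{\m}{\mathfrak m}

\begin{document}
\title{Universality of sticky Brownian motion\\ in condensing particle systems without duality}
\author{Claude}
\date{Autonomous unpublished manuscript}
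\maketitle

\begin{abstract}
We consider particles on $\Z$ that perform zero-range jumps and are exchanged, at a much higher rate, between neighbouring occupied sites. Apart from two-sided bounds, only the behaviour of the rates at infinity is prescribed. The class contains the symmetric inclusion process, but for a general member no duality and no invariant measure is known. We prove that in the condensation regime the density field converges, as a process and from general initial profiles, to a \emph{Howitt--Warren process}, the flow of mass whose $n$-point motions are sticky Brownian motions. Its characteristic measure is given by an elliptic \emph{cell problem}.

As a consequence, the variance of the density field found by Carinci, Giardin\`a and Redig for the inclusion process holds throughout the class, with an explicit stickiness parameter. This proves their universality conjecture for these systems. Along the way we characterize Howitt--Warren processes by a martingale problem.
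\end{abstract}

\section{Introduction}

In a condensing particle system the mass gathers in large piles, which then move, merge and break. One would like a macroscopic law for this evolution, playing the role that the hydrodynamic equation plays in the absence of condensation. The best understood example is the symmetric inclusion process (SIP) \cite{GKRV} with small diffusivity. Its piles have been described on fixed finite graphs \cite{GRV,BDG} and on large complete graphs \cite{CGG}.

On $\Z$, Carinci, Giardin\`a and Redig \cite{CGR} solved the two-particle dynamics and used self-duality to compute the limiting variance of the density field of the SIP. The answer is expressed through \emph{sticky Brownian motion}. Ayala, Carinci and Redig \cite{ACR} obtained it in real time by Mosco convergence. For much smaller diffusivity, Kim and Landim \cite{KL} proved that finitely many piles of the SIP on a large torus converge to coalescing Brownian motions. All three works concern the inclusion process itself. It was conjectured in \cite[Section 2.6]{CGR} that the variance formula, and the appearance of sticky Brownian motion, are \emph{universal} and persist in condensing systems without duality.

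In this paper we prove the conjecture for an infinite-dimensional class of nearest neighbour systems, and we identify the full law of the limiting field. We use no duality, attractiveness, reversibility or invariant measure.

The main result is Theorem \ref{thm:main}: the density field converges to a Howitt--Warren process. The microscopic rates survive only through a finite measure on $[0,1]$, which describes how piles split. It is not read off directly from the rates, but solves a homogenization problem on three sites. Its total mass is explicit, and this gives the conjectured variance (Corollary \ref{cor:var}). To identify the limit we prove that a martingale problem characterizes the Howitt--Warren process (Theorem \ref{thm:mp}); finding one was left open in \cite[Section 1.4]{SSS}. Finally, the conjecture also mentions zero-range processes. Proposition \ref{prop:sharp} shows that, for finite mass and diffusive spreading, these never have such a limit.

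\section{Model definitions and results}

\subsection{The setting}

Configurations $\eta\in\{0,1,\dots\}^{\Z}$ have finitely many particles, and $\eta^{x,y}$ is $\eta$ after one particle has moved from $x$ to $y$.

\begin{definition}[Generator]
For $\theta>0$ the process $\{\eta(t):t\ge0\}$ has generator
\begin{multline}\label{gen}
\mathcal Lf(\eta)=\frac12\sum_{x\in\Z}\Big\{\big[g(\eta_x)+\theta s(\eta_x,\eta_{x+1})\big]\big[f(\eta^{x,x+1})-f(\eta)\big]\\
+\big[g(\eta_{x+1})+\theta s(\eta_x,\eta_{x+1})\big]\big[f(\eta^{x+1,x})-f(\eta)\big]\Big\}.
\end{multline}
\end{definition}

This is the general form of nearest neighbour rates that depend on the two sites involved and have current $\frac12(g(\eta_x)-g(\eta_{x+1}))$. The function $s$ need not be symmetric.

\begin{condition}[Rates]\label{cond}
There are constants $0<c_0\le C_0$ and a H\"older continuous function $\sigma:[0,1]\to[c_0,C_0]$ such that
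\begin{itemize}
\item[(i)] $c_0n\le g(n)\le C_0n$ and $c_0nm\le s(n,m)\le C_0nm$ for all $n,m\ge0$;
\item[(ii)] $g(n)/n\to1$ as $n\to\infty$, and $\dfrac{s(n,m)}{nm}-\sigma\Big(\dfrac n{n+m}\Big)\to0$ as $n\wedge m\to\infty$.
\end{itemize}
\end{condition}

\begin{remark}[Examples]
The SIP is $g(n)=n$, $s(n,m)=nm$. The factorized rates $g(n)(1+\theta g(m))$ are allowed for every $g$ as above, and have $\sigma=1$; for nonlinear $g$ even the equation for the mean density is not closed. The choice $s(n,m)=(n+m)\min(n,m)$ gives $\sigma(r)=1/\max(r,1-r)$.
\end{remark}

We let $\e\to0$ and choose $\theta=\theta_\e$ and a unit of mass $N=N_\e$ with
\begin{equation}\label{regime}
\e\theta_\e\to\vartheta\in(0,\infty],\qquad N_\e\to\infty .
\end{equation}
In the terminology of \cite{CGR}, $\vartheta<\infty$ is the \emph{sticky regime} and $\vartheta=\infty$ the \emph{absorbed regime}. No relation between $N$ and $\e$ is imposed. The density field is
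\[
\pi^\e_t=\frac1N\sum_{x\in\Z}\eta_x(\e^{-2}t)\,\delta_{\e x}.
\]
It takes values in the space $\mathcal M$ of locally finite measures on $\R$, with the vague topology. Throughout, $\omega(y)=(1+y^2)^{-1}$.

\subsection{Sticky Brownian motions and the Howitt--Warren process}

Let $\nu$ be a finite measure on $[0,1]$ and put
\[
\beta_+(k)=2\int\sum_{j=0}^{k-2}(1-q)^j\,\nu(dq),\qquad \beta_+(1)=0.
\]
For $\mathbf x\in\R^n$ and nonempty $J\subset\{1,\dots,n\}$, let $x_J=\max_{i\in J}x_i$, and let $k_J(\mathbf x)$ be the number of $i\in J$ attaining the maximum. The \emph{Howitt--Warren martingale problem} asks for a continuous square integrable semimartingale $\mathbf B$ in $\R^n$ such that, for all $i,j,J$,
\begin{equation}\label{HW}
d\langle B_i,B_j\rangle=\one_{B_i=B_j}\,dt,\qquad B_J(t)-\int_0^t\beta_+(k_J(\mathbf B))\,dt'\ \text{ is a martingale.}
\end{equation}
This problem is well posed \cite{HW}; we use the formulation of \cite[Section 2.2]{SSS}. Each coordinate is a standard Brownian motion. The transition functions $P^{(n)}_t$ are the $n$-point motions of a stochastic flow of kernels $K_{0,t}$.

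\begin{definition}[Howitt--Warren process]
The Howitt--Warren process with characteristic measure $\nu$ and zero drift is $\pi_t=\int\pi_0(dx)K_{0,t}(x,\cdot)$. It is a Markov process, and $\E\,\pi_t^{\otimes n}=\pi_0^{\otimes n}P^{(n)}_t$.
\end{definition}

For $\nu=0$ the mass is carried by coalescing Brownian motions. A multiple of Lebesgue measure gives the flow of Le Jan and Raimond \cite{LR}.

\subsection{The cell problem}

Consider a pile spread over three consecutive sites, with fractions $p$, $1-p-q$, $q$ of its mass. On the triangle $\T=\{p,q\ge0,\ p+q\le1\}$ define, for $\delta\ge0$,
\[
\K_1=p\partial_p^2+2\partial_p,\qquad \K_2=q\partial_q^2+2\partial_q,\qquad \B=2+p\partial_p+q\partial_q,
\]
\[
\K^\delta=\sigma_1^\delta\K_1+\sigma_2^\delta\K_2,\qquad
\sigma_1^\delta=\sigma\Big(\frac p{(1-q)\vee\delta}\Big),\qquad \sigma_2^\delta=\sigma\Big(\frac{1-p-q}{(1-p)\vee\delta}\Big).
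\]
We call $(0,1)$ and $(1,0)$ the \emph{corners}; the coefficients of $\K^0$ are defined away from them. Let $\alpha$ be the measure on the two legs of $\T$ given by
\[
\int f\,d\alpha=\int_0^1\frac{f(0,1-r)+f(r,0)}{\sigma(r)}\,dr .
\]
Writing $p=|\xi|^2$ and $q=|\xi'|^2$ with $\xi,\xi'\in\R^4$, we identify functions on $\T$ with $O(4)\times O(4)$-invariant functions on the closed unit ball of $\R^8$. Then $\K_1=\frac14\Delta_\xi$ and $\K_2=\frac14\Delta_{\xi'}$, and on the sphere $\B$ equals $2$ plus half the outer normal derivative. By \cite[Theorem 6.31]{GT}, for $\delta>0$ and smooth $\varphi$ the Robin problem
\[
\K^\delta f=0,\qquad \B f=\varphi(q)\ \text{ on }\{p+q=1\}
\]
has a unique solution $f^\delta_\varphi$ of class $C^2$ on the closed ball. By uniqueness it is invariant.

\begin{proposition}[Characteristic measure]\label{prop:nu}
There is a finite measure $\nu_\sigma$ on $[0,1]$ such that
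\[
\int\varphi\,d\nu_\sigma=\frac12\lim_{\delta\to0}\int f_\varphi^\delta\,d\alpha\qquad\text{for all smooth }\varphi .
\]
It has no atoms at $0$ and $1$, and $\nu_\sigma([0,1])=\frac12\int_0^1dr/\sigma(r)$. If $\sigma$ is constant, then $\nu_\sigma(dq)=dq/(2\sigma)$.
\end{proposition}

\subsection{Main results}

\subsubsection{Scaling limit of the density field}

\begin{theorem}[Universality]\label{thm:main}
Assume Condition \ref{cond} and \eqref{regime}. Let the initial configurations be deterministic, with $\pi^\e_0\to\pi_0$ in $\mathcal M$ and $\sup_\e\langle\pi_0^\e,\omega\rangle<\infty$.
\begin{itemize}
\item[a)] $\pi^\e$ converges in law in $D([0,\infty),\mathcal M)$ to the Howitt--Warren process started from $\pi_0$ with characteristic measure $\nu=\nu_\sigma/\vartheta$ (so $\nu=0$ if $\vartheta=\infty$).
\item[b)] The mass sits in single-site piles of order $N$: for all $T,R<\infty$,
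\[
\lim_{\delta\to0}\limsup_{\e\to0}\E\int_0^T\frac1N\sum_{|x|\le R/\e}\eta_x(\e^{-2}t)\,\one_{\eta_x(\e^{-2}t)\le\delta N}\,dt=0 .
\]
\end{itemize}
\end{theorem}

The measure $\pi_0$ may have infinite mass and need not be atomic. So the theorem covers the formation of piles from a flat profile as well as their later motion.

\subsubsection{A martingale problem for the limit}

Let $\nu$ have no atoms at $0$ and $1$, and define for $0<r<1$
\[
\beta(r)=2\int\Big(\frac{\one_{r>1-q}}{q}-\frac{\one_{r<1-q}}{1-q}\Big)\nu(dq).
\]
By Fubini's theorem,
\begin{equation}\label{beta}
\int_0^1|\beta(r)|\,dr\le4\nu([0,1]),\qquad \int_0^1kr^{k-1}\beta(r)\,dr=\beta_+(k).
\end{equation}
Let $H_t$ be a process of nondecreasing right-continuous functions on $\R$, continuous in $t$ for the $L^1_{\rm loc}$ topology. Put $\pi_t=dH_t$ and $X_t(u)=\inf\{y:H_t(y)\ge u\}\in[-\infty,\infty]$. If $u$ lies in a jump interval $(a,b)=(H_t(y-),H_t(y))$, set $\beta_t(u)=\beta(\frac{u-a}{b-a})$; otherwise set $\beta_t(u)=0$. For $f\in C_c^\infty(\R)$, with $f(\pm\infty)=0$, let
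\[
Z_t(\phi,f)=\int\phi(u)f(X_t(u))\,du .
\]

\begin{definition}[Martingale problem]\label{def:mp}
We say that $H$ solves $\mathrm{MP}(\nu)$ if $\sup_{t\le T}\langle\pi_t,\omega\rangle$ has all moments for every $T$ and, in some filtration, the processes $Z(\phi,f)$, for $\phi$ polynomial and $f\in C_c^\infty$, are continuous semimartingales with drift and brackets
\begin{gather}
\Big(\int\phi(u)\big(\tfrac12f''+\beta_t(u)f'\big)(X_t(u))\,du\Big)dt,\label{drift}\\
d\langle Z(\phi,f),Z(\tilde\phi,\tilde f)\rangle=\Big(\iint\phi(u)\tilde\phi(v)\,(f'\tilde f')(X_t(u))\,\one_{X_t(u)=X_t(v)}\,du\,dv\Big)dt.\label{bracket}
\end{gather}
\end{definition}

\begin{theorem}[Characterization]\label{thm:mp}
If $H$ solves $\mathrm{MP}(\nu)$, then $\pi=dH$ is a Howitt--Warren process with characteristic measure $\nu$. Conversely, for a finite measure $\pi_0$, the distribution function of the Howitt--Warren process solves $\mathrm{MP}(\nu)$.
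\end{theorem}

\subsubsection{Variance of the density field}

\begin{corollary}[Universal variance]\label{cor:var}
Assume Condition \ref{cond} and \eqref{regime}, with $\vartheta<\infty$ and $N=1/\e$. Let the $\eta_x(0)$ be i.i.d.\ with mean $\rho$ and finite variance for $|x|\le\ell_\e$, and zero elsewhere, where $\e\ell_\e\to\infty$ at an arbitrary speed. Define $\gamma$ by
\[
\sqrt2\,\gamma=\vartheta\Big(\int_0^1\frac{dr}{\sigma(r)}\Big)^{-1}.
\]
Then for every Schwartz function $f$ the limit $v(t)=\lim_{\e\to0}\E\big(\e\sum_xf(\e x)(\eta_x(\e^{-2}t)-\rho)\big)^2$ exists, and for $\lambda>0$
\begin{equation}\label{var}
\int_0^\infty e^{-\lambda t}v(t)\,dt=\frac{\gamma\rho^2}{\sqrt{2\lambda}+\gamma\lambda}\Big(\frac2{\sqrt\lambda}\int f^2-\iint f(x)f(y)e^{-\sqrt\lambda|x-y|}\,dx\,dy\Big).
\end{equation}
\end{corollary}

\begin{remark}[Comparison with the SIP]
For $\sigma=1$ this is the formula of \cite[Section 2.5.4]{CGR}, with the same $\gamma$. In the first version of that paper the double integral is printed with a plus sign. The minus sign agrees with the covariances computed there and with \cite{ACR}.
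\end{remark}

The last result shows that the exchange term cannot be dropped, and that the class has limits which the SIP does not have.

\begin{proposition}[Extent of the universality class]\label{prop:sharp}\leavevmode
\begin{itemize}
\item[a)] Take $s=0$, $N\to\infty$ particles, and arbitrary rates $g=g_\e$ with $g_\e(0)=0$. If $\sup_\e\E\langle\pi_t^\e,y^2\rangle<\infty$ for all $t$, then no subsequence of $\pi^\e$ converges in law to a Howitt--Warren process.
\item[b)] For $\sigma(r)=1+\kappa(2r-1)$ we have $\int(1-2q)\,\nu_\sigma(dq)=-\kappa/18+o(\kappa)$ as $\kappa\to0$. So for small $\kappa\ne0$ the limit is not a Le Jan--Raimond flow.
\end{itemize}
\end{proposition}

\subsection{Discussion}

\paragraph{Coalescing regime.} In our notation \cite{KL} treats the SIP with $\theta\gg\e^{-3}\log(1/\e)$, started from finitely many piles. Theorem \ref{thm:main} gives coalescence for all $\theta\gg\e^{-1}$, which is the optimal range, and for general rates and profiles. On the other hand, \cite{KL} works on the torus and follows labelled piles, which we do not.

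\paragraph{Other routes to sticky flows.} The derivations of Howitt--Warren flows in \cite{HW,SSS} start from walks in a space-time random environment, whose $n$-point motions are Markov before the limit is taken. Here this structure appears only in the limit. A field built from sticky Brownian motions was proposed heuristically for the SIP in \cite[Section 3.1]{ACR}.

\paragraph{Origin of the tools.} That piles move and merge through short excursions on two and three sites is the picture of \cite{GRV,KL}. Correcting test functions in slow-fast systems goes back to \cite{PSV}. Quantile functions are used for coalescing mass flows in \cite{KvR}. Our uniqueness proof rests on \cite{HW} and on the superposition principle \cite{Fi,Tr}, of which \cite{BK} gives a version with a potential.

\paragraph{Open problems.} We do not treat non-gradient rates, longer jumps, or the case $\vartheta=0$. If $s$ is homogeneous of a degree other than two, we expect splitting rates that depend on the mass of the pile, and hence other limits.

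\subsection{Organization of the paper}

Section \ref{sec:cell} solves the cell problem. Section \ref{sec:limit} shows that limit points of the particle system solve $\mathrm{MP}(\nu)$, which gives Theorem \ref{thm:main} once Theorem \ref{thm:mp} is proved in Section \ref{sec:mp}. Section \ref{sec:app} contains the proofs of Corollary \ref{cor:var} and Proposition \ref{prop:sharp}.

\section{The cell problem: proof of Proposition \ref{prop:nu}}\label{sec:cell}

The coefficients of $\K^0$ are in general discontinuous at the corners. We deal with this by a barrier. In this section $C^2$ refers to invariant functions on the closed ball. We use the maximum principle: if $\delta>0$, $\K^\delta f\le0$, and $\B f\ge0$ on the sphere, then $f\ge0$.

\begin{lemma}[Supersolutions]\label{lem:super}
There is a function $e(\kappa)$, tending to $0$ as $\kappa\to0$, with the following property. Let $\varphi$ be smooth with $|\varphi|\le2$, let $\kappa>0$ and $0<\delta\le \exp(-3/\kappa)$. Then there is $\bar f\in C^2$, constant and at least $1$ near the corners, such that
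\[
\K^{\delta'}\bar f\le0\quad(0\le\delta'\le\delta),\qquad \B\bar f\ge\varphi-2\kappa\ \text{ on }\{p+q=1\},\qquad \int\bar f\,d\alpha\le\int f^\delta_\varphi\,d\alpha+e(\kappa).
\]
\end{lemma}

\begin{proof}
Put $n=1-p-q$, $c_1=c_0/(12C_0)$ and $W=p+c_1n^2\le1-q$. For any $\sigma_1,\sigma_2\in[c_0,C_0]$ and $\K=\sigma_1\K_1+\sigma_2\K_2$,
\[
\K W\ge2\sigma_1-8c_1C_0,\qquad \sigma_1pW_p^2+\sigma_2qW_q^2\le(\sigma_1+4c_1C_0)W .
\]
Hence $\K(-\log W)\le(12c_1C_0-\sigma_1)/W\le0$. On $\{n=0\}$ we have $(p\partial_p+q\partial_q)(-\log W)=-1$. Set
\[
V=-\log(p+c_1n^2)-\log(q+c_1n^2)\ge0 .
\]
It is smooth away from the corners and satisfies $\K V\le0$. Also $V\ge\log(1/\delta)$ where $p\vee q\ge1-\delta$.

Let $k$ be smooth, concave and nondecreasing, with $k(r)=r$ for $r\le1$ and $k$ constant on $[2,\infty)$. Put $\bar f=k(f^\delta_\varphi+\kappa V)$. The maximum principle gives $|f^\delta_\varphi|\le1$, so $\bar f$ is constant on $\{p\vee q\ge1-\delta\}$. Elsewhere $\K^{\delta'}=\K^\delta$, and concavity gives $\K^{\delta'}\bar f\le0$. On $\{n=0\}$, with $k$ and $k'$ evaluated at $f^\delta_\varphi+\kappa V$,
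\[
\B\bar f=k'\varphi+2(k-k'f^\delta_\varphi)-2\kappa k' .
\]
If the argument is at most $1$, then $k'=1$ and $k\ge f_\varphi^\delta$. Otherwise $k\ge1$, and $2(k-k'f_\varphi^\delta)\ge2(1-k')\ge(1-k')\varphi$. In both cases $\B\bar f\ge\varphi-2\kappa$. Finally $\bar f\le f^\delta_\varphi+\min(\kappa V,3)$. We take $e(\kappa)=\int\min(\kappa V,3)\,d\alpha$, which tends to $0$ because $\alpha$ does not charge the corners.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nu}]
By the maximum principle $f^{\delta'}_\varphi\le\bar f+\kappa$ for $0<\delta'\le\delta$. Integrate against $\alpha$ and let $\delta'\to0$, then $\delta\to0$, then $\kappa\to0$. This gives $\limsup\int f^\delta_\varphi d\alpha\le\liminf\int f^\delta_\varphi d\alpha$. The limit is a positive linear functional of $\varphi$, hence a measure. For $\varphi=2$ we have $f_\varphi^\delta=1$, which gives the total mass.

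The function $\bar f$ associated with $\varphi=0$ has $\B\bar f\ge2$ near the corners. So $f^\delta_{\tilde\varphi}\le\bar f+\kappa$ whenever $0\le\tilde\varphi\le2$ is supported close enough to $\{0,1\}$. Therefore $\nu_\sigma(\{0,1\})\le C(\kappa+e(\kappa))$ for all $\kappa$, and it vanishes. The last claim follows from the integration by parts formula
\begin{equation}\label{ibp}
\int_\T(\K_1+\K_2)f\,dp\,dq+\int_0^1\big(f(0,1-r)+f(r,0)\big)dr=\int_0^1(\B f)(1-q,q)\,dq .
\end{equation}
It holds for polynomials, and extends to $C^2$ as in the next proof.
\end{proof}

The particle system will produce the adjoint of the cell problem, in the following weak form.

\begin{lemma}[Uniqueness for the adjoint problem]\label{lem:adj}
Let $\Pi_1,\Pi_2$ be equivalent finite measures on $\T$ such that $\Pi_i=\sigma_i^0\Pi$ on the open triangle, for some measure $\Pi$. Let $\mu',\mu''$ be finite measures on $\{p+q=1\}$ that agree away from the corners, and let $c\ge0$. Suppose that for all polynomials $f$
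\begin{equation}\label{adj}
\int\K_1f\,d\Pi_1+\int\K_2f\,d\Pi_2+c\int f\,d\alpha=\int(f+pf_p)\,d\mu'+\int(f+qf_q)\,d\mu'' .
\end{equation}
Then $\Pi_1,\Pi_2$ do not charge $\partial\T$, and $\mu'=\mu''=2c\,\nu_\sigma(dq)$.
\end{lemma}

\begin{proof}
Approximate $f\in C^2$ on the ball by polynomials and average over $O(4)\times O(4)$. The averages are polynomials in $p,q$, so \eqref{adj} holds for all $f\in C^2$.

Take $f=\delta k(p/\delta)$ with $k\in C_c^\infty$, $k'(0)=1$, and let $\delta\to0$. Then $\K_1f\to2\one_{p=0}$ boundedly and the other terms vanish, so $\Pi_1(p=0)=0$. In the same way $\Pi_2(q=0)=0$. The choice $f=\delta^2k((1-p-q)/\delta)$ with $k''(0)=1$ shows that $p\Pi_1+q\Pi_2$ does not charge $\{p+q=1\}$. By equivalence, neither measure charges $\partial\T$.

Put $\mu=(\mu'+\mu'')/2$. For $\bar f$ as in Lemma \ref{lem:super}, equation \eqref{adj} reads $\int\K^0\bar f\,d\Pi+c\int\bar f\,d\alpha=\int\B\bar f\,d\mu$. Hence $\int(\varphi-2\kappa)\,d\mu\le c\int f^\delta_\varphi d\alpha+c\,e(\kappa)$, and in the limit $\int\varphi\,d\mu\le2c\int\varphi\,d\nu_\sigma$. The same holds for $-\varphi$, so $\mu=2c\nu_\sigma$. This measure does not charge the corners, so $\mu'=\mu''$.
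\end{proof}

\section{Scaling limit: proof of Theorem \ref{thm:main}}\label{sec:limit}

\subsection{Outline of the proof and notation}

Most of the time the piles are isolated. Stickiness is produced by the rare configurations in which two or three nearby sites are occupied. We first bound the time spent in these configurations. We then identify their rescaled occupation measures, one pattern at a time, and use them to compute the drift and bracket of a corrected test function.

From now on time is macroscopic. Put
\[
z_x=\frac{\eta_x}N,\qquad g_x=\frac{g(\eta_x)}N,\qquad s_x=\frac{s(\eta_x,\eta_{x+1})}{N^2},\qquad h_x(t)=\sum_{y\le x}z_y(t)-\sum_{y\le0}z_y(0),
\]
and $H^\e_t(y)=h_{\lfloor y/\e\rfloor}(t)$, so that $dH_t^\e=\pi^\e_t$. A jump across the \emph{bond} $j$, which joins the sites $j$ and $j+1$, changes only the \emph{height} $h_j$, by $\pm1/N$. Let $D_j^\pm$ be the forward and backward difference quotients in $h_j$ with step $1/N$, and $D_j^2=N(D_j^+-D_j^-)$. The generator and its carr\'e du champ are
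\[
L=\frac{A+\theta S}{2\e^2},\qquad AF=\sum_j\big(g_{j+1}D_j^+F-g_jD_j^-F\big),\qquad SF=\sum_js_jD_j^2F,
\]
\[
\Gamma(F)=\frac1{2\e^2}\sum_j\Big[\Big(\frac{g_{j+1}}N+\theta s_j\Big)(D_j^+F)^2+\Big(\frac{g_j}N+\theta s_j\Big)(D_j^-F)^2\Big].
\]
If $F$ is a polynomial in finitely many bounded heights, bond $j$ contributes to $(A+\theta S)F$ the amount
\begin{equation}\label{taylor}
(g_{j+1}-g_j)\,\partial_{h_j}F+\theta s_j\,\partial^2_{h_j}F+O\big(N^{-1}(z_j+z_{j+1}+\theta s_j)\big).
\end{equation}
The error vanishes if $F$ is affine in $h_j$, and it inherits every factor of $F$ that does not depend on $h_j$.

For a finite set $I\subset\Z$ let $z_I=\prod_{x\in I}z_x$. With $\Delta$ the discrete Laplacian, a direct computation gives
\begin{equation}\label{mono}
\begin{aligned}
Az_I&=\sum_{x\in I}(\Delta g)_x\,z_{I\setminus x}-\frac1N\sum_{\{x,x+1\}\subset I}(g_x+g_{x+1})\,z_{I\setminus\{x,x+1\}},\\
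Sz_I&=-2\sum_{\{x,x+1\}\subset I}s_x\,z_{I\setminus\{x,x+1\}}.
\end{aligned}
\end{equation}
For a local function $F$ and a smooth compactly supported $\chi$ we write $F^\chi=\sum_x\chi(\e x)\tau_xF$, where $\tau_x$ is the shift. Constants $C$ do not depend on $\e$.

\subsection{A priori estimates}

Let $\omega_x=\omega(\e x)$, $Y=\langle\pi^\e,\omega\rangle$ and $T_K=K\wedge\inf\{t:Y_t+|h_0(t)|>K\}$.

\begin{lemma}[Moments and tightness]\label{lem:tight}
For all $p\ge1$, $T<\infty$ and small $\e$, we have $\E\sup_{t\le T}Y_t^p\le C_{p,T}(1+Y_0)^p$. Moreover $\limsup_\e\mathbb P(T_K<T)\to0$ as $K\to\infty$, and the processes $H^\e$ are tight for the $L^1_{\rm loc}$ topology, with continuous limit points.
\end{lemma}

\begin{proof}
Put $Q=\theta\sum\omega_x^2s_x$ and $U=\sum\omega_x^2z_xz_{x+1}\le CY^2$. From $|\omega'|+|\omega''|\le C\omega$ and \eqref{mono},
\begin{equation}\label{lyap}
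|LY|\le CY,\qquad\Gamma(Y)\le C(Y+Q),\qquad L(\e^2U)\le CY^2-Q .
\end{equation}
Let $W=1+Y^2+\ell\e^2U$ with $1\le\ell\le1/\e$. Then $LW\le C\ell W+(C-\ell)Q$. A jump across bond $j$ changes $W$ by at most $C\e\omega_j(1+Y)/N$, so $\Gamma(W)\le CW(W+Q)$. Taylor's formula gives, for $p\ge2$,
\[
LW^p\le C_p\ell W^p+(C_p-p\ell)W^{p-1}Q .
\]
For $\ell$ large the last term is nonpositive, so $e^{-C_p\ell t}W_t^p$ is a supermartingale. Since $p$ is arbitrary, the maximal inequality gives the moment bounds.

By \eqref{lyap}, $\E\int_{T'}^{T''}Q\,dt\le C(\delta+\e^2)$ for stopping times $T'\le T''\le(T'+\delta)\wedge T$. For $\psi\in C_c^\infty$ the function $F=\int\psi H^\e$ has $|LF|\le CY$, $\Gamma(F)\le C(Y+Q)$, and jumps of order $\e/N$. So $F$ is tight by Aldous' criterion, with continuous limits. If $\int\psi=1$ then $|h_0-F|\le CY$, which gives the claim on $T_K$. Helly's theorem gives compact containment, and tightness of $H^\e$ follows.
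\end{proof}

Up to time $T_K$ the heights are bounded on every macroscopic interval. For a local function $\phi$ set
\[
\|\phi\|_{K,R}=\E\int_0^{T_K}\sum_{|x|\le R/\e}|\tau_x\phi|\,dt .
\]
We write $\phi\preceq a_\e$ if $\|\phi\|_{K,R}=O(a_\e)$ for all $K,R$, and $\phi\prec a_\e$ if $\|\phi\|_{K,R}=o(a_\e)$ for all $K,R$. For example $z_0\preceq1$.

\begin{lemma}[Several occupied sites]\label{lem:multi}\leavevmode
\begin{itemize}
\item[a)] $\theta z_0z_1\preceq1$, and $z_0z_r\preceq\e$ uniformly in $1\le r\le1/\e$.
\item[b)] If $|I|=3$, then $z_I\prec\e$. If moreover $I$ contains two neighbours, then $\theta z_I\preceq\e$.
\item[c)] If $|I|=4$ and $I$ contains two neighbours, then $\theta z_I\prec\e$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $0\le\chi\le1$, equal to $1$ on $[-R,R]$ and supported in $(-R-1,R+1)$. By Dynkin's formula,
\begin{equation}\label{dyn}
\E\int_0^{T_K}(A+\theta S)F\,dt=O\big(\e^2\sup_{t\le T_K}|F|\big),
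\end{equation}
where the supremum is over all realizations. If $I$ contains two neighbours, \eqref{mono} gives $Sz_I\le-2c_0z_I$ and $Az_I\le C\sum_{x\in I}z_{I\setminus x}$. So \eqref{dyn} with $F=z_I^\chi$ yields
\begin{equation}\label{rec}
\theta\|z_I\|_{K,R}\le C\sum_{x\in I}\|z_{I\setminus x}\|_{K,R+1}+C\e^2 .
\end{equation}
In particular $\theta z_0z_1\preceq1$, and so $z_0z_1\preceq\e$.

Let $\zeta$ be smooth and nonincreasing, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. For $2\le r\le1/\e$ take
\[
F=\sum_{k\ge2}f(k)(z_0z_k)^\chi,\qquad f(k)=(k\wedge r-1)_+\,\zeta(\e k).
\]
Then $SF=0$ and $|F|\le C/\e$. The first differences of $f$ are bounded, and $\Delta f(k)=\one_{k=1}-\one_{k=r}+O(\e)$. Summation by parts gives
\[
AF=(g_0z_1+z_0g_1)^\chi-(g_0z_r+z_0g_r)^\chi+O(\e).
\]
Now \eqref{dyn} proves a). With \eqref{rec} this proves the second claim of b).

We show $z_0z_kz_{k+l}\prec\e$ for all $l\ge1$ by induction on $k$. The cases $k=1$ and $l=1$ are already known. Let $k_0\ge2$, fix a large $n$, and take
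\[
F=\sum_{k\ge k_0,\ l\ge2}\zeta\Big(\frac{k+l}n\Big)(z_0z_kz_{k+l})^\chi .
\]
Again $SF=0$, and $|F|\le C$. After summation by parts, $AF$ is a sum over triples of sites, with gaps $k$ and $l$, of terms $g_xz_yz_{y'}$ multiplied by the second difference of the coefficient in the variable $x$. Triples with $k=k_0-1$ or $l=1$ contribute $o(\e)$ to \eqref{dyn}. So do the terms in which $\chi$ is differentiated, as they carry an extra factor $\e$. The other second differences are at most $C\chi\,n^{-2}$. For $k=k_0$ and $k+l\le n$, the one in the leftmost site equals $-\chi$. By a), $\sum_{k,l\le4n}z_0z_kz_{k+l}\preceq n\e$, with a constant independent of $n$. Hence
\[
\limsup_{\e\to0}\e^{-1}\|z_0z_{k_0}z_{k_0+l}\|_{K,R}\le C/n .
\]
Letting $n\to\infty$ proves b). Then c) follows from \eqref{rec}.
\end{proof}

\subsection{Occupation measures}

Consider the following weights, each of which is $\preceq1$ by Lemma \ref{lem:multi}:
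\[
\begin{array}{lll}
\text{one site:}& z_0,\quad g_0 &\text{heights }(a,b),\\
\text{two sites:}&\theta s_0,\quad \e^{-1}z_0z_1,\quad \e^{-1}g_0z_r,\quad \e^{-1}z_0g_r\ \ (r\ge1)&\text{heights }(a,u,b),\\
\text{three sites:}&\e^{-1}\theta s_1z_3,\quad \e^{-1}\theta z_1s_2,\quad \e^{-1}\theta z_1z_2z_3&\text{heights }(a,u,v,b).
\end{array}
\]
To a weight $\phi$ involving the sites $x_1<\dots<x_k$ we attach the random measure
\[
dt\sum_x(\tau_x\phi)\ \delta_{\e x}(dy)\otimes\delta_{\tau_x(h_{x_1-1},h_{x_1},\dots,h_{x_k})} .
\]
These measures are tight. Fix a subsequence along which they converge vaguely, jointly with $H^\e\to H$, in law. We denote the limit measures by $[\phi]$ and put $\pi=dH$. By Lemma \ref{lem:tight} the heights are locally bounded in probability, so polynomials in the heights are admissible test functions. We use two rules.
\begin{itemize}
\item[(R1)] Each height may be read at any bond, at bounded distance, of the same gap between the sites $x_i$ (or of the same outer half-line). Indeed the error is the weight times $z_y$ for a further site $y$, and this is $\prec1$ by Lemma \ref{lem:multi}.
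\item[(R2)] Comparable weights give equivalent measures. On the open set where the limiting masses involved are positive, $g_x$ may be replaced by $z_x$, and $s_x$ by $\sigma(\frac{z_x}{z_x+z_{x+1}})z_xz_{x+1}$. This is Condition \ref{cond} together with $N\to\infty$.
\end{itemize}
All identities below hold almost surely, and $M=b-a$.

\begin{lemma}[One site]\label{lem:one}
We have $[z_0]=dt\,\pi_t(dy)\,\delta_{(H_t(y-),H_t(y))}$. Moreover $[g_0]=\varkappa\,[z_0]$, where $c_0\le\varkappa_t(y)\le C_0$ and $\varkappa_t=1$ on the atoms of $\pi_t$.
\end{lemma}

\begin{proof}
In a Lipschitz test function, replace $h_{x-1}$ and $h_x$ by the averages of $H^\e$ over $[\e x-\delta,\e x]$ and $[\e x,\e x+\delta]$. The error is at most $C\sum_{1\le|r|\le2\delta/\e}z_0z_r\preceq\delta$. The averaged functional is continuous in $H^\e$. Let $\e\to0$ and then $\delta\to0$. The second claim is (R2).
\end{proof}

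In the next two lemmas $\chi=\chi(t,y)$ is smooth with compact support, and $G$ is a polynomial. We use that if $F_\e$, $\partial_tF_\e$ and $\E\int_0^{T_K}\Gamma(F_\e)\,dt$ tend to zero, then $\int LF_\e\,dt\to0$ in probability.

\begin{lemma}[Two neighbouring sites]\label{lem:two}
We have $[\theta s_0]=[z_0]\otimes\one_{a<u<b}\,du$. The measures $[\e^{-1}g_0z_1]$ and $[\e^{-1}z_0g_1]$ both equal
\[
\mu_1:=[z_0]\otimes\frac{\one_{a<u<b}\,du}{\vartheta\,\sigma((u-a)/M)} .
\]
\end{lemma}

\begin{proof}
Let $\Psi=(u-a)(b-u)G(a,u,b)$ and $F=\Psi(h_{-1},h_0,h_1)=z_0z_1G$. Take $F_\e=\e^2F^\chi$, for which $\Gamma(F_\e)\le C\e^2(Y+Q)$. By \eqref{taylor} and Lemma \ref{lem:multi}, up to terms $\prec1$,
\[
(A+\theta S)F=(g_1z_1+g_0z_0)G+\theta s_0\Psi_{uu}.
\]
By (R1) the term $g_1z_1G$ gives the integral of $MG(a,a,b)=\Psi_u(a,a,b)$ against $[g_0]$. Likewise $g_0z_0G$ gives that of $-\Psi_u(a,b,b)$. Hence
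\[
\int\chi\,\Psi_{uu}\,d[\theta s_0]=\int\chi\Big(\int_a^b\Psi_{uu}\,du\Big)d[g_0].
\]
Every polynomial is of the form $\Psi_{uu}$, and $[g_0]=[z_0]$ on $\{a<b\}$. This proves the first claim. So $[\theta s_0]$ is carried by $\{a<u<b\}$, and (R2) gives the second.
\end{proof}

\begin{lemma}[Two piles at distance two]\label{lem:three}
With $\nu=\nu_\sigma/\vartheta$, the measures $\mu'=[\e^{-1}g_0z_2]$ and $\mu''=[\e^{-1}z_0g_2]$ both equal
\[
\mu_2=[z_0]\otimes2M\,\nu(dq),\qquad u=b-qM .
\]
Moreover, with $\Pi_1=[\e^{-1}\theta s_1z_3]$ and $\Pi_2=[\e^{-1}\theta z_1s_2]$, for every $G=G(a,u,v,b)$,
\begin{multline}\label{cell}
\int\chi\,\big(2G_u+(u-a)G_{uu}\big)d\Pi_1+\int\chi\,\big((b-v)G_{vv}-2G_v\big)d\Pi_2\\
+\int\chi\,\big(G(a,a,u,b)+G(a,u,b,b)\big)d\mu_1\\
=\int\chi\,\big(G+(u-a)G_u\big)\big|_{v=u}\,d\mu'+\int\chi\,\big(G-(b-v)G_v\big)\big|_{v=u}\,d\mu'' .
\end{multline}
\end{lemma}

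\begin{proof}
For $r\ge2$ define $\mu_r=\frac12([\e^{-1}g_0z_r]+[\e^{-1}z_0g_r])$. We take $F_\e=\e F^\chi$, where $F$ is a polynomial divisible by $z_xz_y$ with $|x-y|\ge2$. For every bond $j$, one of these two factors sits outside $\{j,j+1\}$. So $\Gamma(F_\e)$ is bounded by a sum of translates of $z_j/N$ and of $\theta s_jz_{y'}$ with $y'\notin\{j,j+1\}$, and its time integral vanishes by Lemma \ref{lem:multi}\,b).

\emph{Step 1: no flux at infinity.} For $r\ge3$ let $F=z_0z_rG(h_{-2},h_1,h_{r+1})$. The bonds $-2$, $1$, $r+1$ do not touch the sites $0$ and $r$, so they contribute $\prec\e$ by Lemma \ref{lem:multi}\,b), c). In the other heights $F$ is affine. Thus, up to terms $\prec\e$,
\[
(A+\theta S)F=\big((\Delta g)_0z_r+z_0(\Delta g)_r\big)G .
\]
By (R1), $\mu_{r+1}+\mu_{r-1}=2\mu_r$ for $r\ge3$. So $\mu_r=\mu_2+(r-2)(\mu_3-\mu_2)$. By Lemma \ref{lem:multi}\,a) the mass of $\mu_r$ on compact sets is bounded in probability, uniformly in $r$. Therefore $\mu_3=\mu_2$.

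\emph{Step 2: the three-site balance.} Let $F=z_1z_3G(h_{-1},h_1,h_2,h_4)$. The bonds $-1$ and $4$ contribute $\prec\e$. The bonds $0$ and $3$ contribute exactly
\[
\big((g_0-g_1)z_3+z_1(g_4-g_3)\big)G .
\]
After division by $\e$ this gives the integral of $\chi G(a,u,u,b)$ against $2\mu_3-2\mu_2=0$. By \eqref{taylor}, the bonds $1$ and $2$ contribute, up to terms $\preceq\e/N$,
\begin{align*}
&z_3\big[(g_2-g_1)(G+z_1G_u)+\theta s_1(2G_u+z_1G_{uu})\big]\\
&\qquad+z_1\big[(g_2-g_3)(G-z_3G_v)+\theta s_2(z_3G_{vv}-2G_v)\big].
\end{align*}
The terms containing $z_1g_2z_3$ are $\prec\e$. The others give \eqref{cell}, by (R1) and Lemma \ref{lem:two}.

\emph{Step 3: identification.} With $G=G(a,b)$ we see that $\mu_2$ and $\mu_1$ have the same marginal in $(t,y,a,b)$. So $\mu_2$ does not charge $\{a=b\}$. By density, \eqref{cell} holds for all smooth $G$. Take $G=k(a,b)f(p,q)$, with $k$ supported in $\{a<b\}$, $p=(u-a)/M$ and $q=(b-v)/M$. The first two integrands become $k\K_1f/M$ and $k\K_2f/M$.

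Disintegrate all measures with respect to a measure in $(t,y,a,b)$ that dominates their marginals and $[z_0]$, and let $\ell$ be the density of $[z_0]$. For almost every $(t,y,a,b)$ with $a<b$, the conditional measures of $\Pi_1/M$, $\Pi_2/M$, $\mu'$, $\mu''$ satisfy \eqref{adj} with $c=M\ell/\vartheta$. The other hypotheses of Lemma \ref{lem:adj} hold by (R2). That lemma gives the result.
\end{proof}

The choice $G=u-a$ in \eqref{cell} shows that $\Pi_1$, and hence $\Pi_2$, has an absolutely continuous time marginal. The same is true of $[g_0]$, $[\theta s_0]$, $\mu_1$ and $\mu_2$. So integrals over $[0,t]$ against these measures converge locally uniformly in $t$.

\subsection{Drift and bracket}

\begin{proposition}[Limit points]\label{prop:limit}
The process $H$ solves $\mathrm{MP}(\nu)$ with $\frac12f''$ in \eqref{drift} replaced by $\frac12\varkappa_tf''$.
\end{proposition}

\begin{proof}
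Let $\Phi'=\phi$ and $\psi=-f'$, so that $Z_t(\phi,f)=\int\psi\,\Phi(H_t)\,dy$. We write $\Phi[\cdot,\dots,\cdot]$ for divided differences. We correct $\Phi(h_0)$ by replacing it with its linear interpolation between the neighbouring heights:
\[
\Lambda=\Phi(h_0)+z_0z_1\Phi[h_{-1},h_0,h_1]=\Phi(h_{-1})+z_0\Phi[h_{-1},h_1]=\Phi(h_1)-z_1\Phi[h_{-1},h_1].
\]
Put $F=\e\Lambda^\psi$. Then $F=\int\psi\,\Phi(H^\e)\,dy+O(\e)$ and $2LF=\e^{-1}((A+\theta S)\Lambda)^\psi$.

Since $\Lambda$ is affine in $h_0$, bond $0$ contributes exactly $(g_1-g_0)\Phi[h_{-1},h_1]$ to $(A+\theta S)\Lambda$. With $\psi_j=\psi(\e j)$, summation by parts gives
\begin{multline*}
\sum_j\psi_j(g_{j+1}-g_j)\Phi[h_{j-1},h_{j+1}]=\sum_j(\psi_{j-1}-\psi_j)\,g_j\Phi[h_{j-1},h_j]\\
-\sum_j\psi_j(g_jz_{j+1}+z_jg_{j+1})\Phi[h_{j-1},h_j,h_{j+1}].
\end{multline*}
The bonds $-1$ and $1$ contribute, up to terms $\preceq\e/N$,
\begin{align*}
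&(g_{-1}-g_0)z_1\Phi[h_{-1},h_{-1},h_1]-2\theta s_{-1}z_1\Phi[h_{-1},h_{-1},h_{-1},h_1]\\
&\qquad+(g_2-g_1)z_0\Phi[h_{-1},h_1,h_1]+2\theta z_0s_1\Phi[h_{-1},h_1,h_1,h_1].
\end{align*}
So $2\int_0^tLF$ converges to the following integrals over the time interval $[0,t]$:
\begin{align*}
&-\int\psi'\Phi[a,b]\,d[g_0]+\int\psi\big(\Phi[u,u,b]+\Phi[a,u,u]\big)d\mu_2\\
&-\Big\{\int2\psi\,\Phi[u,u,u,b]\,d\Pi_1-\int2\psi\,\Phi[a,v,v,v]\,d\Pi_2\\
&\qquad\qquad+\int\psi\big(\Phi[a,a,b]+2\Phi[a,u,b]+\Phi[a,b,b]\big)d\mu_1\Big\}.
\end{align*}
The expression in braces is the left side of \eqref{cell} for $G=\Phi[a,u,b]+\Phi[a,v,b]$. Indeed $(u-a)\Phi[a,u,b]=\Phi[u,b]-\Phi[a,b]$ and $(b-v)\Phi[a,v,b]=\Phi[a,b]-\Phi[a,v]$, and it suffices to differentiate these twice. Differentiating them once shows that the right side of \eqref{cell} is
\[
\int\psi\big(2\Phi[a,u,b]+\Phi[u,u,b]+\Phi[a,u,u]\big)d\mu_2 .
\]
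Therefore
\[
\int_0^tLF\ \longrightarrow\ \frac12\int f''\,\Phi[a,b]\,d[g_0]+\int f'\,\Phi[a,u,b]\,d\mu_2 .
\]
For $c=b-qM$ we have $M^2\Phi[a,c,b]=\int_a^b\phi(u)\big(\one_{u>c}/q-\one_{u<c}/(1-q)\big)du$. By Lemmas \ref{lem:one} and \ref{lem:three}, the limit is the claimed drift.

For the bracket, note that $D_j^\pm F=\e\psi_j\Phi[h_{j-1},h_{j+1}]+O(\e(z_{j-1}+z_{j+2}))$. By Lemma \ref{lem:multi}\,b), $\int_0^t\Gamma(F)\to\int\psi^2\Phi[a,b]^2\,d[\theta s_0]$, and likewise for cross terms. By Lemma \ref{lem:two} this is \eqref{bracket}.

The martingales $F-\int LF$, stopped at $T_K$, have uniformly vanishing jumps. For such martingales the local martingale property and the brackets pass to the limit \cite[IX.1.17, VI.6.26--29]{JS}, in the filtration generated by $H$ and the occupation measures. The moment bounds follow from Lemma \ref{lem:tight} and Fatou's lemma.
\end{proof}

\begin{remark}[Measurable $\phi$]\label{rem:meas}
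After stopping, only a bounded range of $u$ enters $Z(\phi,f)$. By the first bound in \eqref{beta} and dominated convergence, the formulas for drift and bracket extend to all bounded measurable $\phi$. This applies to $\mathrm{MP}(\nu)$ and to its version with $\varkappa$.
\end{remark}

\subsection{Condensation and conclusion of the proof}

It remains to remove $\varkappa$, which can differ from $1$ only on the diffuse part of $\pi_t$.

\begin{lemma}[No diffuse mass]\label{lem:atom}
Almost surely, $\pi_t$ is purely atomic for almost every $t$.
\end{lemma}

\begin{proof}
Fix $f\in C_c^\infty$ and stop at a bounded time, before which $H$ is bounded on the support of $f$. Partition the $u$-axis into intervals $I$ of length $\delta$. Let $\bar f_t(u)$ be the average of $f\circ X_t$ over the interval $I(u)$ containing $u$, and put
\[
R^\delta_t=\sum_I\big(Z_t(\one_I,f^2)-\delta^{-1}Z_t(\one_I,f)^2\big)=\int\big(f(X_t(u))-\bar f_t(u)\big)^2du .
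\]
By It\^o's formula its drift is
\[
\int(f-\bar f_t)(\varkappa_tf''+2\beta_tf')\,du+\int f'^2\big(\varkappa_t-\ell^\delta_t(u)\big)du,
\]
where $f,f',f'',\varkappa_t$ are evaluated at $X_t(u)$ and $\ell_t^\delta(u)=\delta^{-1}|\{v\in I(u):X_t(v)=X_t(u)\}|$.

Let $\delta\to0$. Then $\bar f_t\to f\circ X_t$ almost everywhere, so $R^\delta$ and the first integral tend to zero by dominated convergence. Also $\ell^\delta_t\to1=\varkappa_t$ inside the jump intervals of $H_t$, while $\ell_t^\delta=0$ almost everywhere outside them. Taking expectations gives $\E\int dt\int f'^2\varkappa_t\,d\pi_t^{\rm diff}=0$, where $\pi_t^{\rm diff}$ is the diffuse part. Since $\varkappa\ge c_0$ and $f$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:limit} and Lemma \ref{lem:atom}, every limit point solves $\mathrm{MP}(\nu)$. Theorem \ref{thm:mp} and tightness give a). By Lemmas \ref{lem:tight} and \ref{lem:one}, the upper limit in b) is at most $\E\int_0^T\pi_t\{y:|y|\le R,\ \pi_t(\{y\})\le\delta\}\,dt$. This tends to zero as $\delta\to0$, by Lemma \ref{lem:atom}.
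\end{proof}

\section{Martingale problem: proof of Theorem \ref{thm:mp}}\label{sec:mp}

We show that the moment measures of a solution satisfy the forward equation of \eqref{HW}, and that this equation has a unique solution.

Identify $\R^n$ with the closed set $E=\{(x_J)_J:\mathbf x\in\R^n\}\subset\R^{2^n-1}$, and define
\[
\A=\frac12\sum_{J,J'}\one_{x_J=x_{J'}}\,\partial_J\partial_{J'}+\sum_J\beta_+(k_J)\,\partial_J ,
\]
with coefficients equal to zero off $E$. By Tanaka's formula, \eqref{HW} is the martingale problem for $\A$ with paths in $E$.

\subsection{Moment equations}

\begin{lemma}[Polynomial martingales]\label{lem:poly}
If $H$ solves $\mathrm{MP}(\nu)$ and $G\in C_c^\infty(\R^{2^n-1})$, then $\langle\pi_t^{\otimes n},G\rangle-\int_0^t\langle\pi_{t'}^{\otimes n},\A G\rangle\,dt'$ is a martingale.
\end{lemma}

\begin{proof}
Write $X_t(\mathbf u)=(X_t(u_1),\dots,X_t(u_n))$. By Remark \ref{rem:meas} and It\^o's product formula, the process $\int\phi(\mathbf u)f(X_t(\mathbf u))\,d\mathbf u$ has drift
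\[
\int\phi(\mathbf u)\Big(\frac12\sum_{i,j}\one_{x_i=x_j}\partial_i\partial_jf+\sum_i\beta_t(u_i)\partial_if\Big)(X_t(\mathbf u))\,d\mathbf u
\]
when $\phi$ and $f$ are products of functions of one variable. The martingale part is a true martingale by the moment bounds. By approximation the formula holds for all bounded measurable $\phi$ and all $f\in C_c^\infty(\R^n)$.

Let $\phi$ be the indicator of one ordering of $u_1,\dots,u_n$. On this set the maximum $x_J$ is attained at a fixed index, that of $u_J=\max_{i\in J}u_i$. So $G$ agrees there with a smooth function $f$ of $X_t(\mathbf u)$. Now sum over the orderings. Since $X_t$ maps Lebesgue measure to $\pi_t$, the drift of $\langle\pi_t^{\otimes n},G\rangle$ is
\[
\int\Big(\frac12\sum_{J,J'}\one_{x_J=x_{J'}}\partial_J\partial_{J'}G+\sum_J\beta_t(u_J)\,\partial_JG\Big)(X_t(\mathbf u))\,d\mathbf u .
\]
Condition on $X_t(\mathbf u)=\mathbf x$. If $x_J$ is an atom, then $u_J$ is the maximum of $k_J$ independent uniform points of its jump interval, so $\beta_t(u_J)$ has mean $\beta_+(k_J)$ by \eqref{beta}. Otherwise $\beta_t(u_J)=0$ and $k_J=1$ almost everywhere. Hence the drift is $\langle\pi_t^{\otimes n},\A G\rangle$.
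\end{proof}

\subsection{Uniqueness for the forward equation}

We use the \emph{superposition principle} (\cite{Fi}, \cite[Theorem 2.5]{Tr}). It states that if a weakly continuous curve of probability measures on $\R^d$ solves the forward equation of a diffusion operator with bounded Borel coefficients, possibly degenerate, then it is the family of time marginals of a solution of the corresponding martingale problem with continuous paths. Our measures may be infinite, so we introduce the weight $\Omega=\prod_i\omega(x_i)$.

\begin{lemma}[Forward equation]\label{lem:fwd}
Let $(\m_t)$ be measures on $E$ such that $\m_t(\Omega)$ is locally bounded in $t$ and $\m_t(G)=\m_0(G)+\int_0^t\m_{t'}(\A G)\,dt'$ for all $G\in C_c^\infty$. Then $\m_t=\m_0P_t^{(n)}$.
\end{lemma}

\begin{proof}
Since $|\A\Omega|\le C\Omega$, the curve $\m_0P_t^{(n)}$ is a solution of this kind, and it suffices to prove uniqueness. By a cutoff, the equation extends to test functions $\Omega G$ with $G\in C_b^2$. If $\m_0=0$, Gronwall's lemma gives $\m_t=0$. Otherwise normalize $\m_0(\Omega)=1$.

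Let $\mathsf a$ be the diffusion matrix of $\A$. Put $\A^\Omega=\A+(\mathsf a\nabla\log\Omega)\cdot\nabla$ and $\kappa=C-\A\Omega/\Omega$, with $C$ so large that $\kappa\ge1$. Then $\tilde\m_t=e^{-Ct}\Omega\,\m_t$ solves the forward equation of $\A^\Omega-\kappa$. We encode the killing by an extra variable $w$:
\[
\hat\m_t=\tilde\m_t\otimes e^{-w}\one_{w>0}\,dw+\Big(\int_0^t\kappa\,\tilde\m_{t'}\,dt'\Big)\otimes\delta_0(dw).
\]
Integration by parts in $w$ shows that this weakly continuous curve of probability measures solves the forward equation of $\one_{w>0}(\A^\Omega-\kappa\partial_w)$. So it is the family of marginals of a solution of that martingale problem. The paths stay in the closed set $E\times[0,\infty)$, and they freeze when $w$ reaches $0$.

Condition on the starting point. Then $w(t)=w(0)-\int_0^t\kappa$ until it reaches $0$, and this hitting time is a stopping time of the $E$-valued component. Girsanov's theorem removes the drift $\mathsf a\nabla\log\Omega$, with a density that is a functional of the path. What is left is the problem \eqref{HW} up to that stopping time. As \eqref{HW} is well posed, so is the stopped problem \cite[Section 6.1]{SV}. Hence $\hat\m_t$ is determined by $\m_0$, and so is $\m_t$.
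\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:mp}}

Let $(\mathcal F_t)$ be the filtration and $\mathcal E\in\mathcal F_{t_0}$. By Lemma \ref{lem:poly}, Lemma \ref{lem:fwd} applies to $\m_t=\E[\one_{\mathcal E}\,\pi_{t_0+t}^{\otimes n}]$. So
\[
\E\big[\pi_{t_0+t}^{\otimes n}\,\big|\,\mathcal F_{t_0}\big]=\pi_{t_0}^{\otimes n}P_t^{(n)}.
\]
Let $f\ge0$ be continuous with compact support, and let $B$ be a standard Brownian motion. H\"older's inequality bounds the $n$-th conditional moment of $\langle\pi_{t_0+t},f\rangle$ by
\[
\Big(\int\big(\E f(x+B_t)^n\big)^{1/n}\pi_{t_0}(dx)\Big)^n\le\Big(C\int e^{-x^2/(Cn)}\pi_{t_0}(dx)\Big)^n\le\big(C'n\langle\pi_{t_0},\omega\rangle\big)^n .
\]
By Carleman's criterion these moments determine the conditional law of $\langle\pi_{t_0+t},f\rangle$ for every such $f$, hence that of $\pi_{t_0+t}$. It is therefore the transition law of the Howitt--Warren process.

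Conversely, let $\pi$ be a Howitt--Warren process with finite mass. Jensen's inequality gives $\E\langle\pi_t-\pi_{t'},f\rangle^4\le C|t-t'|^2$ for Lipschitz $f$, so $\pi$ has a continuous version. By the Markov property the conclusion of Lemma \ref{lem:poly} holds for all $G\in C_b^2$. For $\phi(u)=nu^{n-1}$ we have $Z_t(\phi,f)=\langle\pi_t^{\otimes n},f(x_{\{1,\dots,n\}})\rangle$, and the computation in that lemma gives \eqref{drift}. The choice $G=f(x_J)\tilde f(x_{J'})$, with $J$ and $J'$ disjoint, gives \eqref{bracket}. \qed

\section{Applications}\label{sec:app}

\subsection{Variance of the density field}

\begin{proof}[Proof of Corollary \ref{cor:var}]
We have $\pi_0^\e\to\rho\,dy$ in probability, and $Y_0$ converges in $L^2$. Apply Theorem \ref{thm:main} conditionally on the initial configuration. Lemma \ref{lem:tight} gives uniform integrability, and the bound $|f|\le C\omega^2$ controls the tails in space. So $v(t)$ is the variance of $\langle\pi_t,f\rangle$ for the Howitt--Warren process started from $\rho\,dy$.

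By \eqref{HW}, the difference $D=B_1-B_2$ is a martingale with bracket $2\one_{D\ne0}\,dt$, and $|D|$ has drift $2\beta_+(2)\one_{D=0}$. By Proposition \ref{prop:nu}, $\beta_+(2)=2\nu([0,1])=1/\bar\gamma$ with $\bar\gamma=\sqrt2\gamma$. So $D$ is the sticky Brownian motion with generator $d^2/dr^2$ away from $0$ and speed measure $dr+\bar\gamma\delta_0$. Its semigroup $P^D_t$ leaves this measure invariant, and its resolvent at the origin is
\[
\int_0^\infty e^{-\lambda t}\,\delta_0P_t^D\,dt=\frac{e^{-\sqrt\lambda|r|}}{2\sqrt\lambda+\bar\gamma\lambda}\,(dr+\bar\gamma\delta_0).
\]
Invariance gives $(dr)P^D_t=dr+\bar\gamma(\delta_0-\delta_0P^D_t)$. By translation invariance,
\[
v(t)=\rho^2\bar\gamma\iint f(x)f(x+r)\,dx\,\big(\delta_0-\delta_0P_t^D\big)(dr).
\]
The Laplace transform of this expression is \eqref{var}.
\end{proof}

\subsection{Extent of the universality class}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
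a) Since $L\langle\pi^\e,y^2\rangle=\sum_xg_x$, the hypothesis bounds $\E\int_0^T\sum_xg_x\,dt$. For $f\in C_c^\infty$ we have $|L\langle\pi^\e,f\rangle|\le C\sum g_x$ and $\Gamma(\langle\pi^\e,f\rangle)\le CN^{-1}\sum g_x$. So the martingale part vanishes, and in any limit $\langle\pi_t,f\rangle$ has finite variation. The limit has mass one. For a Howitt--Warren process of mass one, the bracket of $\langle\pi_t,f\rangle$ has mean $\E\int_0^t\one_{B_1=B_2}f'(B_1)^2\,dt'$. This is positive for suitable $f$ and $t$.

b) Consider any system with this $\sigma$, with $\vartheta=1$ and $\pi_0\ne0$. Step 3 of Lemma \ref{lem:three}, together with Lemma \ref{lem:atom}, provides a finite measure $\Pi$ on the open triangle such that
\[
\int\K^0f\,d\Pi+\int f\,d\alpha=2\int\B f\,d\nu_\sigma\qquad(f\in C^2).
\]
The choice $f=p+q$ bounds the mass of $\Pi$ uniformly in small $\kappa$. Given a polynomial $P$, take $f$ with $(\K_1+\K_2)f=P$ and $\B f=0$, and compare with \eqref{ibp}. This shows that $\Pi$ converges weakly to Lebesgue measure as $\kappa\to0$. Now $f=p-q$ gives
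\[
6\int(1-2q)\,\nu_\sigma(dq)=2\int(\sigma_1^0-\sigma_2^0)\,d\Pi+\int_0^1\frac{2r-1}{\sigma(r)}\,dr .
\]
The function $(\sigma^0_1-\sigma^0_2)/\kappa$ does not depend on $\kappa$. It is bounded, continuous away from the corners, and has zero Lebesgue integral over $\T$. So the first term on the right is $o(\kappa)$. The second is $-\kappa/3+O(\kappa^2)$.
\end{proof}

\end{document}
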